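\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title,titletoc]{appendix}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\length}{length}

\title{A Two-sided Brennan Theorem for Jordan Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\omega_i$ and $\omega_e$ be the harmonic measures on the two sides
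of a Jordan curve. We prove that if $N$ disjoint disks of radius $r$
each satisfy $\omega_i\ge u$ and $\omega_e\ge v$, then
\[
  N^{(a-b)^2/4}\,u^{a^2}v^{b^2}\le r^{(a+b)^2/2-o(1)},\qquad a,b\ge0.
\]
The case $N=1$ is Beurling's two-sided estimate. The case $b=0$ is
Brennan's conjecture, of which we obtain a new proof by a length-area
method. We show that a single corner is extremal for the sums
$\sum\omega_i(B)^{a^2}\omega_e(B)^{b^2}$ if and only if $|a-b|\ge2$.
As an application, a H\"older condition on the exterior Riemann map of a
chord-arc curve gives, for $p$ above an explicit threshold, the sharp
upper limit on $s$ for the interior Dirichlet problem in $B^s_{p,p}$.
\end{abstract}

\tableofcontents

\section*{AI disclosure}
This paper, including its proofs, was written by an AI system. It has
not been refereed.

\section{Introduction and statement of the results}

\subsection{Introduction}
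Let $\Gamma$ be a bounded Jordan curve, let $\Omega_i$ and $\Omega_e$ be
its inside and outside in the Riemann sphere, and let $\omega_i$ and
$\omega_e$ be their harmonic measures at fixed base points. If $\Gamma$
is the unit circle $\T=\partial\D$, both measures give mass about $r$ to
a disk of radius $r$ centered on the curve. At a corner the two sides
compete. If the interior angle is $2\pi\theta$, the disk $B$ of radius
$r$ about the vertex has
\[
  \omega_i(B)\asymp r^{1/(2\theta)},\qquad
  \omega_e(B)\asymp r^{1/(2-2\theta)}.
\]
For $a,b>0$, the product $\omega_i(B)^{a^2}\omega_e(B)^{b^2}$ is largest
when $\theta=a/(a+b)$, and then it has size $r^{(a+b)^2/2}$. By the
length-area method of Ahlfors and Beurling, no disk on any Jordan curve
does better:
\begin{equation}\label{eq:beurling}
  \omega_i(B)^{a^2}\omega_e(B)^{b^2}\lesssim r^{(a+b)^2/2}.
\end{equation}
The case $a=b$ is the main estimate of Bishop, Carleson, Garnett and
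Jones \cite{BCGJ}; see also \cite{GM}.

Integral estimates require sums over many disks, and there a fractal
curve may do better than a corner. For one side of the curve this is
the subject of Brennan's conjecture \cite{Bre}. In the form studied by
Carleson and Makarov \cite{CM}, it asserts that
\begin{equation}\label{eq:brennan}
  \sum_B\omega_i(B)^q\lesssim r^{q/2-\varepsilon},\qquad q\ge4,
\end{equation}
for disjoint disks of radius $r$, so that the tip of one slit is
extremal. Carleson and Makarov proved this for large $q$, and showed
that it fails for $q<4$. The conjecture was settled in 2026 by OpenAI
\cite{OAI}. Binder, Ivrii, Prause and Smirnov \cite{BIPS} shortened the
argument and obtained the bound $t^2/4$, $|t|\le2$, for the universal
integral means spectrum of bounded maps. Both proofs compare the
numbers of maxima and saddles of potentials defined in one domain.

The same sums govern the Dirichlet problem with Besov data. For
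$1<p<\infty$ and $0<s<1$, let $\mathcal B^s_{p,p}(\Omega_i)$ consist of
the harmonic functions $F$ with
\[
  \iint_{\Omega_i}|\nabla F(z)|^p
  \operatorname{dist}(z,\Gamma)^{(1-s)p-1}\,dA(z)<\infty,
\]
and, for rectifiable $\Gamma$, let $B^s_{p,p}(\Gamma)$ be the Besov space
with respect to arclength. Wei and Zinsmeister \cite{WZ1} proved that
\begin{equation}\label{eq:trace}
  \operatorname{Tr}_\Gamma\mathcal B^s_{p,p}(\Omega_i)=B^s_{p,p}(\Gamma)
\end{equation}
on radial-Lipschitz curves when $|s-1/p|\le1/2$, and that corners
prevent a larger range. In \cite{WZ2} they used \cite{BIPS} to obtain a
band of parameters valid for all chord-arc curves. For $p\ge4$ its upper
edge is again $s=1/p+1/2$, the value given by a slit.

Estimate \eqref{eq:beurling} takes both sides into account, but only one
disk. Estimate \eqref{eq:brennan} allows many disks, but ignores the
room taken up by $\Omega_e$, and so it is never sharp at a corner of
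angle less than $2\pi$. This suggests the following question: for which
exponents does one corner remain extremal when \eqref{eq:beurling} is
summed over many disks?

\subsection{Statement of main theorems}
We write $A\lesssim B$ when $A\le CB$ with $C$ independent of the scale
and of the disks, and $A\asymp B$ when this holds in both directions.
Our main result contains both \eqref{eq:beurling}, up to a factor
$r^{-\varepsilon}$, and \eqref{eq:brennan}.

\begin{theo}\label{thm:main}
Let $\Gamma$ be a bounded Jordan curve. Suppose that $N\ge1$ disjoint
open disks $B_j$ of radius $r\le1/2$ satisfy $\omega_i(B_j)\ge u>0$ and
$\omega_e(B_j)\ge v>0$. Then, for all $a,b\ge0$,
\begin{equation}\label{eq:main}
  N^{(a-b)^2/4}\,u^{a^2}v^{b^2}
  \le r^{(a+b)^2/2}\exp\Bigl(C(a+b)^2\sqrt{\log(1/r)}\Bigr),
\end{equation}
where $C$ depends only on $\Gamma$ and the base points.
\end{theo}

This leads to a complete answer to the question above. Put
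\[
  \Sigma_\Gamma(a,b;r):=\sup\sum_B\omega_i(B)^{a^2}\omega_e(B)^{b^2},
\]
the supremum being taken over families of disjoint disks of radius $r$.

\begin{theo}\label{thm:corner}
\begin{itemize}
\item[\rm(1)] If $a,b\ge0$ and $|a-b|\ge2$, then for every bounded Jordan
curve and every $\varepsilon>0$,
\[
  \Sigma_\Gamma(a,b;r)\lesssim r^{(a+b)^2/2-\varepsilon}.
\]
\item[\rm(2)] If $a,b>0$ and $|a-b|<2$, there are a chord-arc curve
$\Gamma$ and $\varepsilon>0$ such that
$\Sigma_\Gamma(a,b;r)\gtrsim r^{(a+b)^2/2-\varepsilon}$ for all small
$r$.
\end{itemize}
\end{theo}

In terms of local exponents, \eqref{eq:beurling} says that
$1/\alpha_i+1/\alpha_e\le2$. Theorem~\ref{thm:main} brings the size of
the set into this inequality.

\begin{cor}\label{cor:dim}
Let $E\subset\Gamma$ be a nonempty set of Hausdorff dimension $d<2$.
Suppose that, at every $x\in E$,
\[
  \limsup_{r\to0}\frac{\log\omega_i(B(x,r))}{\log r}\le\alpha_i,\qquad
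  \limsup_{r\to0}\frac{\log\omega_e(B(x,r))}{\log r}\le\alpha_e.
\]
Then $2\alpha_i>d$, $2\alpha_e>d$, and
\begin{equation}\label{eq:dim}
  \frac1{2\alpha_i-d}+\frac1{2\alpha_e-d}\le\frac2{2-d}.
\end{equation}
\end{cor}

Equality holds in \eqref{eq:dim} at every corner and on every smooth
arc. A stronger bound,
$d\le(2\alpha_i\alpha_e-\alpha_i-\alpha_e)/(\alpha_i\alpha_e-1)$, was
conjectured, as we recall it, by Astala, Prause and Smirnov in lectures;
we have no printed reference. Inequality \eqref{eq:dim} agrees with that
bound to first order along the curve $1/\alpha_i+1/\alpha_e=2$. We do
not prove the stronger bound, and we do not find the extremal growth of
$\Sigma_\Gamma$ when $|a-b|<2$.

Finally, we return to \eqref{eq:trace}. Let $\varphi_i$ and $\varphi_e$
be conformal maps of the inside and outside of $\T$ onto $\Omega_i$ and
$\Omega_e$. On a chord-arc curve there is always some $\gamma\in(0,1)$
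such that
\begin{equation}\label{eq:holder}
  \frac{\length\varphi_e(I)}{\length\varphi_e(J)}
  \lesssim\Bigl(\frac{|I|}{|J|}\Bigr)^\gamma
  \qquad\text{for all arcs }I\subset J\subset\T.
\end{equation}
For instance, a reverse H\"older inequality with exponent $q$ for
$|\varphi_e'|$ gives $\gamma=1-1/q$. This condition on the exterior
improves the range for the interior.

\begin{theo}\label{thm:besov}
Let $\Gamma$ be a chord-arc curve satisfying \eqref{eq:holder}. If
\[
  p\ge\Bigl(\frac{2-\gamma}{1-\gamma}\Bigr)^2,\qquad
  \frac1p\le s<\frac1p+\frac1{2-\gamma},
\]
then \eqref{eq:trace} holds, and the weighted energy of the Poisson
extension of $f$ is comparable to the $p$th power of the Besov seminorm
of $f$. For every $\gamma$, this comparison fails at
$s=1/p+1/(2-\gamma)$ on some curve satisfying \eqref{eq:holder}.
\end{theo}

The proof of Theorem~\ref{thm:main} is independent of \cite{OAI,BIPS}.
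The classical proof of \eqref{eq:beurling} maps each side of $\Gamma$ to
a segment by an angle function. For $N$ disks, we map each side to the
Grushin half-plane, a negatively curved surface. The two maps have
energies at most $\log(1/u)-\frac12\log N$ and
$\log(1/v)-\frac12\log N$, up to bounded terms. We combine them by
geodesic interpolation, and a length-area inequality in the plane then
gives, for $0\le\theta\le1$,
\begin{multline}\label{eq:scheme}
  \theta^2\Bigl(\log\frac1u-\frac12\log N\Bigr)
  +(1-\theta)^2\Bigl(\log\frac1v-\frac12\log N\Bigr)\\
  \ge\frac14\log\frac1{Nr^2}-C\sqrt{\log(1/r)}.
\end{multline}
With $\theta=a/(a+b)$, this is \eqref{eq:main}.

Several ideas come from elsewhere. The form of \eqref{eq:dim} is that of
Bers's inequality for quasi-Fuchsian groups \cite{Bers}. Geodesic
interpolation is a standard tool for maps into nonpositively curved
spaces \cite{KS}. Our length-area inequality uses the contact sets of
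the Alexandrov--Bakelman--Pucci method \cite{CC}. It is akin to the
$L\log L$ inequalities for Jacobians in \cite{Mu,AIPS}; see \cite{Gue}
for recent sharp inequalities for Hessians. The example for
Theorem~\ref{thm:corner}(2) is a two-sided version of the branching
construction of \cite{CM}.

Section~\ref{sec:prelim} describes the Grushin half-plane, and
Section~\ref{sec:triangles} proves three facts about its triangles.
Section~\ref{sec:area} contains the length-area inequality.
Theorem~\ref{thm:main} and its first consequences are proved in
Section~\ref{sec:main}, the example is built in
Section~\ref{sec:sharp}, and Section~\ref{sec:besov} treats Besov
traces. The appendix justifies the use of Stokes' formula.

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{The Grushin half-plane}
Let $\G:=\{\zeta=m+i\sigma:\ m\ge0\}$ and $\rho:=\sqrt m$. We give $\G$
the metric
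\[
  \frac{|d\zeta|^2}{4m}=d\rho^2+\frac{d\sigma^2}{4\rho^2},
\]
whose curvature is $-2/m$, and write $d_\G$ for the distance. It induces
the usual topology. The maps $\zeta\mapsto\bar\zeta$ and
$\zeta\mapsto\zeta+i\sigma_0$ are isometries, and $\rho$ is
$1$-Lipschitz.

For $m>0$ the geodesic equation is $\zeta''=(\zeta')^2/(2m)$. Its
solutions trace out the lines $\sigma=\mathrm{const}$ and the cycloids
\begin{equation}\label{eq:cycloid}
  \zeta=i\sigma_0+R^2c(\phi),\qquad
  c(\phi):=\sin^2\phi+i(\phi-\sin\phi\cos\phi),\qquad 0<\phi<\pi.
\end{equation}
Here $c'(\phi)=2e^{i\phi}\sin\phi$, and $R\phi$ is arclength. Along any
geodesic we have
\begin{equation}\label{eq:geo}
  \zeta'=2\rho V,\qquad \zeta''=2V^2,\qquad
  d\arg\zeta'=\frac{d\sigma}{2m},
\end{equation}
where $|V|$ is the speed.

Since $\rho$ is concave along geodesics, each set
$\{\rho\ge\varepsilon\}$ is complete and has convex boundary. It is
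therefore CAT(0), by the Cartan--Hadamard theorem, and so is $\G$, the
completion of the union of these sets; see \cite[Part~II]{BH}. Write
$[p,q]_\theta$ for the point a fraction $\theta$ of the way along the
geodesic from $p$ to $q$. Then
\begin{equation}\label{eq:npc}
  d_\G\bigl([p,q]_\theta,[p',q']_\theta\bigr)
  \le(1-\theta)\,d_\G(p,p')+\theta\,d_\G(q,q').
\end{equation}

\subsection{The Heron cone}
For $(\zeta_1,\zeta_2,\zeta_3)\in\G^3$ put
\[
  Q:=2(m_1m_2+m_2m_3+m_3m_1)-m_1^2-m_2^2-m_3^2
     -(\sigma_1+\sigma_2+\sigma_3)^2,
\]
and define the \emph{Heron cone} $\HH:=\{Q\ge0\}\subset\G^3$. The
condition can be written as
$(\sum\sigma_j)^2+2\sum m_j^2\le(\sum m_j)^2$, so $\HH$ is a convex cone
in the Euclidean sense. By Heron's formula, it says that
$\rho_1,\rho_2,\rho_3$ are the sides of a triangle whose area
$\mathcal A$ satisfies $|\sum\sigma_j|\le4\mathcal A$.

The Neuberg--Pedoe inequality \cite{Ped} states that
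\begin{equation}\label{eq:pedoe}
  \sum m_j\cot A_j\ge4\mathcal A
  \qquad\text{whenever }A_j>0,\ A_1+A_2+A_3=\pi,
\end{equation}
with equality when $A_j$ is the angle opposite the side $\rho_j$. Hence
\begin{equation}\label{eq:cot}
  \sum m_j\cot A_j\ge\Bigl|\sum\sigma_j\Bigr|\qquad\text{on }\HH.
\end{equation}

These definitions have a simple origin, which we will not need. The
Grushin half-plane is the Heisenberg group modulo rotations, and the
displacements between any three points of a Heisenberg group form a
triple in $\HH$.

\section{Triangles in the Grushin half-plane}\label{sec:triangles}

\subsection{Geodesic convexity of the Heron cone}

\begin{prop}\label{prop:convex}
If $(p_1,p_2,p_3)$ and $(q_1,q_2,q_3)$ belong to $\HH$, then so does
$([p_j,q_j]_\theta)_{j=1}^3$ for every $0\le\theta\le1$.
\end{prop}

\begin{proof}
\textbf{Step 1. The second fundamental form.}
Where all $m_j>0$, the boundary $\partial\HH$ is smooth, because
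$\sum\partial Q/\partial m_j=2\sum m_j>0$. We show that its second
fundamental form is nonnegative. By continuity and conjugation, it is
enough to work at a point where $\sum\sigma_j=-4\mathcal A<0$. Near such
a point $\HH=\{G\ge0\}$, with $G:=4\mathcal A+\sum\sigma_j$.

Let $A_j$ be the angles of the triangle at that point, let
$c_j:=\cot A_j$, and let $R$ be the common value of $\rho_j/\sin A_j$.
Take a geodesic $(\zeta_j(t))$ of $\G^3$ tangent to $\partial\HH$ at
$t=0$, and write $V_j(0)=e^{iA_j}(n_j+iy_j)$ with $n_j,y_j$ real. For
real numbers $b_j$ with sum zero, set
\[
  f(t):=\sum_j\bigl(m_j(t)\cot(A_j+tb_j/R)+\sigma_j(t)\bigr).
\]
By \eqref{eq:pedoe}, $f\ge G$ along the geodesic, with equality at
$t=0$. Thus $f'(0)=G'(0)=0$ and $G''(0)\le f''(0)$. Using
\eqref{eq:geo}, we find $f'(0)=2R\sum n_j$ and
\[
  \tfrac12f''(0)=\sum\re\bigl[(c_j+i)(x_j+iy_j)^2\bigr]
  =\sum\bigl[c_j(x_j^2-y_j^2)-2x_jy_j\bigr],
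\]
where $x_j:=n_j-b_j$. Since $\sum n_j=0$, we are free to choose any
$x_j$ with sum zero. Take
\[
  x_1=c_3(y_1-y_2)+c_2(y_1-y_3),
\]
and define $x_2,x_3$ cyclically. The identity $c_1c_2+c_2c_3+c_3c_1=1$
shows that $c_jx_j-y_j$ does not depend on $j$. Therefore
$\sum c_jx_j^2=\sum x_jy_j$, and $\frac12f''(0)=-y^{\mathsf T}By$ with
\[
  B=\begin{pmatrix}c_0&-c_3&-c_2\\-c_3&c_0&-c_1\\-c_2&-c_1&c_0
  \end{pmatrix},\qquad c_0:=c_1+c_2+c_3.
\]
Each $c_j+c_k$, $j\ne k$, is positive. Moreover
$c_0^2=2+c_1^2+c_2^2+c_3^2$ and
$\det B=2(c_1+c_2)(c_2+c_3)(c_3+c_1)$. Hence $B$ is positive definite,
and $G''(0)\le0$.

\textbf{Step 2. Passage to global convexity.}
This step is standard; compare \cite{Bis}. Let $h$ be the signed
distance to $\partial\HH$, positive outside $\HH$. By Step~1 its Hessian
is nonnegative on $\partial\HH$, so locally $h''\ge-C|h|$ along
unit-speed geodesics. By Sturm comparison, $h$ cannot be positive on a
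short interval and vanish at both ends. Thus $\HH$ is locally convex
where all $m_j>0$.

The set $\HH_\varepsilon:=\HH\cap\{m_1,m_2,m_3\ge\varepsilon\}$ is
therefore locally convex. It is also closed and connected by Euclidean
segments. A shortest path in $\HH_\varepsilon$ between two of its points
is a local geodesic of the CAT(0) space $\G^3$, hence a geodesic. So
$\HH_\varepsilon$ is convex. Finally, $\HH$ is the closure of
$\bigcup\HH_\varepsilon$, because
$\HH+(\varepsilon,\varepsilon,\varepsilon)\subset\HH_\varepsilon$.
\end{proof}

\subsection{The chord map}
For interior points $p,q$ of $\G$, define
\begin{equation}\label{eq:chord}
  \delta(p,q):=\int_q^p\frac{d\sigma}{2m},\qquad
  \Delta(p,q):=p+\bar q-2\rho(p)\rho(q)e^{i\delta(p,q)},
\end{equation}
the integral being taken along the geodesic. If $p$ or $q$ lies on
$\partial\G$, put $\Delta(p,q):=p+\bar q$. Then
$\Delta:\G\times\G\to\G$ is continuous, $\Delta(p,p)=0$, and
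$\Delta(q,p)=\overline{\Delta(p,q)}$.

If $q$ and $p$ have parameters $\phi_0<\phi$ on the cycloid
\eqref{eq:cycloid}, then $\delta=\phi-\phi_0$. Substituting
$2c(\phi)=1-e^{2i\phi}+2i\phi$ into \eqref{eq:chord} gives
\begin{equation}\label{eq:slide}
  \Delta(p,q)=R^2c(\delta).
\end{equation}
In other words, $\Delta$ slides the arc from $q$ to $p$ back to the foot
of its cycloid.

\begin{lemma}\label{lem:lip}
For each $q\in\G$, the map $p\mapsto\Delta(p,q)$ is $1$-Lipschitz on
$\G$.
\end{lemma}

\begin{proof}
We may assume that $q$ is interior. By continuity and conjugation, it
suffices to bound the differential in the situation of
\eqref{eq:slide}, with $\phi_0\ne\pi/2$. Use $\ell=d_\G(p,q)=R\delta$ and
$R$ as coordinates for $p$. The point $\Delta(p,q)$ has the same
coordinates with respect to the cycloids issuing from $0$. By the Gauss
lemma, the two metrics are $d\ell^2+J^2dR^2$ and $d\ell^2+J_0^2dR^2$,
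where $J$ and $J_0$ are the normal components of
$\partial\zeta/\partial R$. Differentiating \eqref{eq:cycloid} shows
that such a component has the form $1-(\phi+\mathrm{const})\cot\phi$. It
vanishes at the initial point, so
\[
  J=1-(\delta+\tan\phi_0)\cot\phi,\qquad J_0=1-\delta\cot\delta\ge0.
\]
The subtraction formula for the cotangent gives
\[
  J\cot\phi_0=\delta+(\cot\phi_0-\cot\phi)J_0.
\]
Now $J_0\cot\delta\le\delta$, which is the inequality
$\sin\delta\cos\delta\le\delta$. Since $\cot\phi\le\cot\delta$, it
follows that $J\cot\phi_0\ge J_0\cot\phi_0$. Since
$-\cot\phi_0\le\cot\delta$, we also have
$J\cot\phi_0\ge\delta\ge-J_0\cot\phi_0$. Therefore $|J|\ge J_0$.
\end{proof}

\begin{lemma}\label{lem:triple}
For all $p_1,p_2,p_3\in\G$,
\[
  \bigl(\Delta(p_2,p_1),\Delta(p_3,p_2),\Delta(p_1,p_3)\bigr)\in\HH.
\]
\end{lemma}

\begin{proof}
By continuity, assume that the points are interior. With indices modulo
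$3$, put $r_j:=\rho(p_j)$, $\delta_j:=\delta(p_{j+1},p_j)$ and
$\kappa:=\delta_1+\delta_2+\delta_3$. Expanding $Q$ gives
\[
  Q=16(r_1r_2r_3)^2\,S\sin\frac\kappa2,\qquad
  S:=\im(g_1+g_2+g_3),\qquad
  g_j:=\frac{e^{i(\delta_j-\kappa/2)}}{r_jr_{j+1}}.
\]
We may assume that $\kappa>0$. By Stokes' formula, the geodesic triangle
is then traversed clockwise, and $\kappa$ is its total absolute
curvature. Thus $\kappa<\pi$ by Gauss--Bonnet. We must prove that
$S\ge0$.

\textbf{Step 1. Development into the plane.}
Along the triangle, let $X:=\rho^{-1}\exp(i\int d\sigma/(2m))$. For a
unit-speed parametrization, $X'/X=-e^{-i\arg\zeta'}/\rho$. By
\eqref{eq:geo}, $X$ moves along a straight segment on each side, with
speed $1/m$. At $p_j$ it turns left through the exterior angle
$\chi_j\in(0,\pi)$. We obtain a broken line with vertices
$X_1,X_2,X_3,X_4=e^{i\kappa}X_1$ and side lengths
$\ell_j=|X_{j+1}-X_j|$. Expanding
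$\overline{(X_j-X_{j-1})}(X_{j+1}-X_j)$ for $j=2,3$ yields
\begin{align*}
  Y_2&:=e^{-i\kappa/2}\bigl(|X_2|^2+\ell_1\ell_2e^{i\chi_2}\bigr)
       =g_2+g_1-\bar g_3,\\
  Y_3&:=e^{-i\kappa/2}\bigl(|X_3|^2+\ell_2\ell_3e^{i\chi_3}\bigr)
       =g_2+g_3-\bar g_1.
\end{align*}
Hence $\im Y_2=\im Y_3=S$, and
\begin{equation}\label{eq:YY}
  \re Y_2\,\re Y_3\le(\re g_2)^2\le|X_2|^2|X_3|^2.
\end{equation}

\textbf{Step 2. Moving one vertex.}
Let $p_3$ move out from $p_2$ along their geodesic. We use $\ell_2$ as
the parameter, so that the speed of $p_3$ is $|X_3|^{-2}$. The side
$p_1p_3$ moves by a Jacobi field whose normal component vanishes at
$p_1$ and is convex. The integral of the absolute curvature $2/m$ along
this side is $2\ell_3$. Consequently,
\begin{equation}\label{eq:kappa}
  \frac{\kappa'}2<\frac{\ell_3\sin\chi_3}{|X_3|^2}.
\end{equation}
Let $\psi:=\arg(|X_2|^2+\ell_1\ell_2e^{i\chi_2})\in[0,\pi)$, so that
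$S=|Y_2|\sin(\psi-\kappa/2)$.

Suppose that $\psi=\kappa/2$ at some $\ell_2>0$. Then $Y_2>0$, $Y_3$ is
real, and $Y_3\sin(\kappa/2)=\ell_2\ell_3\sin\chi_3>0$. By
\eqref{eq:YY} and \eqref{eq:kappa},
\[
  \psi'=\frac{|X_2|^2\sin\psi}{\ell_2Y_2}
  =\frac{|X_2|^2\ell_3\sin\chi_3}{Y_2Y_3}
  \ge\frac{\ell_3\sin\chi_3}{|X_3|^2}>\frac{\kappa'}2.
\]
At $\ell_2=0$ we have $\psi=\kappa=0$ and
$\psi'=\ell_1\sin\chi_2/|X_2|^2$, which again exceeds $\kappa'/2$ by
\eqref{eq:kappa}. Thus $\psi-\kappa/2$ starts at zero and has positive
derivative at each of its zeros. It is therefore positive for
$\ell_2>0$, and $S>0$.
\end{proof}

\section{A length-area inequality for many disks}\label{sec:area}

Let $B(c_j,3r)$, $1\le j\le N$, be disjoint disks in $\D$. Put
\begin{equation}\label{eq:XU}
  X:=\C\setminus\bigcup_j\overline{B(c_j,r)},\qquad
  U(z):=\frac1{2N}\sum_j\log\bigl|(z-c_j)^2-r^2/4\bigr|.
\end{equation}
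The form $\lambda:=(U_x\,dy-U_y\,dx)/(2\pi)$ is closed on $X$ and has
period $1/N$ around each disk. We place two poles in each disk only to
avoid a degeneracy when $N=1$.

Let $g$ be a Borel field of nonnegative quadratic forms on $X$, locally
bounded and continuous outside a closed set of area zero. We call a
continuous map $K:X\times X\to\G$ a \emph{$g$-admissible kernel} if
\begin{itemize}
\item[$(K_1)$] $K(z,z)=0$ and $K(w,z)=\overline{K(z,w)}$;
\item[$(K_2)$] $(K(z_2,z_1),K(z_3,z_2),K(z_1,z_3))\in\HH$ for all
$z_1,z_2,z_3\in X$;
\item[$(K_3)$] for every $w\in X$ and every piecewise analytic path
$\gamma$ from $z$ to $z'$ in $X$,
\[
  d_\G\Bigl(K(z,w),\ K(z',w)+i\int_\gamma\lambda\Bigr)
  \le\length_g(\gamma).
\]
\end{itemize}

\begin{prop}\label{prop:area}
Suppose that a $g$-admissible kernel exists, and let
$L:=\log(1/(Nr^2))$. Then, with an absolute constant $C$,
\[
  \EE:=\iint_{X\cap B(0,20)}\tr g\,dA\ge\frac L4-C\sqrt L.
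\]
\end{prop}

\begin{proof}
Put $T:=1/(100Nr^2)$ and $M:=\re K$. Since $L\ge\log9$, we may assume
that $\log T\ge4$ and $\EE<\infty$.

\textbf{Step 1. Contact sets.}
For $\xi\in\C$ and $1\le t\le T$, let $Z(\xi,t)$ be the set of points
where
\[
  U(z)+\re(\bar\xi z)-t|z|^2/2
\]
attains its maximum over $\C$. With $f:=2\,\partial U/\partial z$, we
have $z\in Z(\xi,t)$ exactly when
\begin{gather}
  \xi=tz-\overline{f(z)},\label{eq:crit}\\
  U(z')-U(z)-\re\bigl(f(z)(z'-z)\bigr)\le t|z'-z|^2/2
  \quad\text{for all }z'.\label{eq:contact}
\end{gather}
In particular $|f'(z)|\le t$. We need three further properties.

(a) \emph{Contact points lie outside the disks $B(c_j,3r)$.} Let $x$ be
a pole of $f$, and average \eqref{eq:contact} over the circle
$|z'-z|=e|z-x|$. This gives $1/(2N)\le te^2|z-x|^2/2$, so
$|z-x|\ge10r/e>7r/2$.

(b) \emph{We have $|z-\xi/t|\le3$, and $Z(\xi,t)\subset B(0,10)$
whenever it has more than one point.} If $|z|\ge2$, then $|f(z)|\le1$.
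If $|z|\le2$, then $U(z')\ge\log3\ge U(z)$ on the circle $|z'-z|=6$, and
\eqref{eq:contact} gives $|f(z)|\le3t$. This proves the first assertion.
The second follows because the maximized function is strictly concave on
segments in $\{|z|\ge4\}$.

(c) \emph{A point $z$ belongs to at most one contact set having more
than one point.} Indeed, $t$ must then be the least constant for which
\eqref{eq:contact} holds, and $\xi$ is given by \eqref{eq:crit}.

Let $\mathcal S$ be the set of pairs $(\xi,t)$ for which $Z(\xi,t)$ has
more than one point. By Lemma~\ref{lem:app}, it is a finite union of
points, analytic arcs called \emph{edges}, and analytic surfaces called
\emph{sheets}. We count the boundary arcs of the sheets among the edges.
On a sheet, $Z=\{z,w\}$ with $z$ and $w$ analytic.

\textbf{Step 2. A coframe on the sheets.}
On a sheet put $\eta:=z-w$, $\tau:=\log t$, and
\[
  \Theta=e_1+ie_2:=\frac{d\xi-z\,dt}{t\eta}.
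\]
The values of the maximized function at $z$ and $w$ are equal.
Differentiating this equality gives
$\re(\bar\eta\,d\xi)=\frac12(|z|^2-|w|^2)\,dt$, that is,
$e_1=-d\tau/2$. Hence $(e_1,e_2)$ is a coframe. We orient the sheet by
\[
  \vol:=e_1\wedge e_2=\tfrac12\,e_2\wedge d\tau.
\]
Let $\alpha_1:=dz/\eta$ and $\alpha_2:=-d\bar w/\bar\eta$.
Differentiating \eqref{eq:crit} at $z$ and at $w$, we obtain
\[
  \alpha_j-k_j\bar\alpha_j=\Theta,\qquad
  |k_1|=|f'(z)|/t,\qquad |k_2|=|f'(w)|/t.
\]
Since $|k_j|\le1$ and $\Theta$ has real rank two, $|k_j|<1$ and
\[
  \alpha_j=\frac{\Theta+k_j\bar\Theta}{1-|k_j|^2}.
\]
Thus $z$ and $w$ are local diffeomorphisms. With respect to the coframe,
their absolute Jacobians are $J_1,J_2$ and their squared
Hilbert--Schmidt norms are $2D_1J_1,\,2D_2J_2$, where
\begin{equation}\label{eq:JD}
  J_j:=\frac{|\eta|^2}{1-|k_j|^2},\qquad
  D_j:=\frac{1+|k_j|^2}{1-|k_j|^2}.
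\end{equation}
Finally, $d\log\eta=\alpha_1+\bar\alpha_2$ and
$d\tau=-\Theta-\bar\Theta$, so
\begin{equation}\label{eq:structure}
  d\Theta=\alpha_1\wedge\bar\Theta+\Theta\wedge\bar\alpha_2
  -\Theta\wedge\bar\Theta=-i(D_1+D_2)\,\vol.
\end{equation}

\textbf{Step 3. The estimate on the sheets.}
Consider the real $1$-forms
\[
  \vartheta:=\im\bigl(\overline{K(z,w)}\,\Theta\bigr),\qquad
  \Lambda:=z^*\lambda-w^*\lambda.
\]
Exchanging $z$ and $w$ changes the signs of $\vartheta$, $\Lambda$ and
$\vol$, so the integrals below do not depend on the labeling.

By $(K_1)$ and $(K_3)$, $K$ is locally Lipschitz, and almost everywhere
on $X\times X$,
\begin{equation}\label{eq:dK}
  dK=\beta_1+\beta_2-i\Lambda,\qquad
  |\beta_1|\le2\sqrt M\,|dz|_g,\qquad|\beta_2|\le2\sqrt M\,|dw|_g.
\end{equation}
Lemma~\ref{lem:app}(3) allows us to use this on the sheets. The
coefficient of $\vol$ in $\im(\bar\beta_1\wedge\Theta)$ is the trace of
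the real matrix of $\beta_1$ in the coframe $(e_1,e_2)$. By the
Cauchy--Schwarz inequality for matrices, it is at most
\[
  2\sqrt{M\tr g(z)}\,\sqrt{2D_1J_1}\le MD_1+2J_1\tr g(z).
\]
The same holds for $\beta_2$. The terms $MD_j$ cancel exactly against
the contribution of \eqref{eq:structure}, and we are left with
\[
  d\vartheta\le2\bigl(J_1\tr g(z)+J_2\tr g(w)\bigr)\vol
  -\tfrac12\,\Lambda\wedge d\tau.
\]

Orient the slice $\mathcal S_t$ in the $\xi$-plane by $e_2>0$. Its
direction is $i\eta$, so the region where the maximum is attained near
$z$ lies on its right. Off $\mathcal S_t$ there is a unique contact
point, and the pullback of $\lambda$ is closed. By (b), its integral
over $|\xi|=14t$ is $1$. Stokes' formula gives
$\int_{\mathcal S_t}\Lambda=1$ for almost every $t$. Together with (a),
(b) and (c), this shows that
\begin{equation}\label{eq:bulk}
  \int_{\mathcal S\cap\{t_0<t<t_1\}}d\vartheta
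  \le2\EE-\frac12\log\frac{t_1}{t_0}.
\end{equation}

\textbf{Step 4. The edges.}
We claim that the boundary integrals of $\vartheta$ along an edge,
summed over the adjacent sheets, are nonnegative. A sheet on which
$z-w\to0$ contributes nothing, since $M=O(|\eta|^2)$ and $K(z,z)=0$. The
other sheets are listed in Lemma~\ref{lem:app}(2). Along the edge,
$\re(\bar z\,d\xi)-|z|^2dt/2$ is the differential of the maximum value,
so it is the same for all $z\in Z$.

\emph{Case 1: $dt\ne0$.} Then $Z$ lies on a circle with center
$o=d\xi/dt$. There is one sheet for each side of the inscribed polygon,
and its slice leaves the edge along the outer normal of that side. Label
the endpoints of each side so that this normal is $i\eta/|\eta|$. The
sides are then ordered cyclically, and every sheet induces on the edge
the orientation of decreasing $\tau$. If a side cuts off an arc of angle
$2A$, then
\[
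  \Theta=\frac{o-z}\eta\,d\tau=-\tfrac12(1+i\cot A)\,d\tau.
\]
The total boundary integrand is therefore
\[
  \tfrac12\sum_{\text{sides}}(M\cot A-\im K)\,|d\tau|.
\]
For a triangle this is nonnegative by $(K_2)$ and \eqref{eq:cot}. A
chord taken in both directions contributes zero, since its two angles
add up to $\pi$. The general case follows by cutting the polygon into
triangles.

\emph{Case 2: $t$ is constant on the edge.} Then $Z$ consists of points
$z_1,\dots,z_n$, in this order on a line. The sheets of the pairs
$(z_k,z_{k+1})$ lie on the side of larger $t$, and the sheet of
$(z_1,z_n)$ lies on the side of smaller $t$. The boundary integrand is
\[
  \Bigl(\sum_k\frac{M(z_k,z_{k+1})}{|z_k-z_{k+1}|}
  -\frac{M(z_1,z_n)}{|z_1-z_n|}\Bigr)\frac{|d\xi|}t.
\]
It is nonnegative by the Cauchy--Schwarz inequality, because $(K_2)$
implies the triangle inequality for $\sqrt M$.

Put $\Pi(t):=\int_{\mathcal S_t}Me_2\ge0$. By Stokes' formula and the
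claim, the left side of \eqref{eq:bulk} is at least
$\Pi(t_0)-\Pi(t_1)$ for almost all $t_0,t_1$. Letting $t_0\to1$, we get
\begin{equation}\label{eq:level}
  \log t\le4\EE+2\Pi(t)\qquad\text{for almost every }t\in(1,T).
\end{equation}

\textbf{Step 5. The last boundary term.}
Let $q:=\sqrt{\tr g}$ on $X\cap B(0,20)$ and $q:=0$ elsewhere. Let $q_j$
be its mean on the annulus $r<|z-c_j|<2r$, and set
\[
  \tilde q:=q+\sum_jq_j\mathbf 1_{B(c_j,3r)},\qquad\text{so that}\qquad
  \|\tilde q\|_2^2\lesssim\EE.
\]
Each annulus contains a circle about $c_j$ of $g$-length $\lesssim rq_j$.
A polygonal path in $B(0,20)$ joining contact points $z,w$ can be
diverted into $X$ along these circles. If it meets the $j$th circle,
then by (a) it has length at least $r$ in $B(c_j,3r)$. Hence $(K_1)$ and
$(K_3)$ show that $\sqrt{M(z,w)}$ is at most a constant times the
integral of $\tilde q$ along the original path.

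Average over the paths of two segments whose middle vertex lies on the
perpendicular bisector of $[z,w]$, within $|\eta|$ of the midpoint. This
gives the usual pointwise bound
\[
  \sqrt{M(z,w)}\lesssim|\eta|\bigl(q^*(z)+q^*(w)\bigr),
\]
where $q^*$ is the Hardy--Littlewood maximal function of $\tilde q$.
Since $J_j\ge|\eta|^2$, property (c) and the maximal theorem yield
\[
  \int_1^T\Pi(t)\,\frac{dt}t=2\int_{\mathcal S}M\,\vol
  \lesssim\|q^*\|_2^2\lesssim\EE.
\]
Now let $L':=\log T=L-\log100$, and average \eqref{eq:level} over
$L'-\sqrt{L'}<\tau<L'$. We obtain
$L'-\sqrt{L'}\le(4+C/\sqrt{L'})\,\EE$, which proves the proposition.
\end{proof}

\section{The two-sided estimate: Theorems \ref{thm:main} and
\ref{thm:corner} (1), Corollary \ref{cor:dim}}\label{sec:main}

\subsection{The kernel of one side}
We keep the disks and the notation of \eqref{eq:XU}. Let $\Gamma$ be a
Jordan curve through $\infty$, let $\Omega$ be one of its sides, and let
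$F$ map $\Omega$ conformally onto the upper half-plane, with
\begin{equation}\label{eq:normal}
  F(\infty)=\infty,\qquad |F|\le1\ \text{ on }\Omega\cap B(0,20).
\end{equation}

\begin{prop}\label{prop:kernel}
Suppose that each set $E_j:=F(\Gamma\cap\overline{B(c_j,r/4)})$ has
Lebesgue measure at least $u\in(0,1]$. Then there is a $g$-admissible
kernel, for a field $g$ which vanishes outside $\Omega$ and satisfies
\begin{equation}\label{eq:energy}
  \iint_{X\cap B(0,20)}\tr g\,dA\le\log\frac1u-\frac12\log N+C,
\end{equation}
with an absolute constant $C$.
\end{prop}

\begin{proof}
\textbf{Step 1. A map into $\G$.}
Let $\mu$ be the average of the normalized Lebesgue measures on the
disjoint sets $E_j\subset[-1,1]$, and let $P$ be its Poisson integral.
Then $P\le1/(Nu)$. For $w$ in the upper half-plane, with $y=\im w$,
define
\[
  h(w):=\frac1\pi\int c\bigl(\arg(w-x)\bigr)\,d\mu(x)\in\G,
\]
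where $c$ is the cycloid of \eqref{eq:cycloid}. We have $\re h=yP$ and
\[
  dh=-\frac{iy}\pi\int\Bigl(\frac{dw}{|w-x|^2}
  -\frac{d\bar w}{(\bar w-x)^2}\Bigr)d\mu(x).
\]
Thus $|\partial h|=P$ and $|\bar\partial h|=y|\nabla P|\le P$. The
pullback of the metric of $\G$ has trace
\begin{equation}\label{eq:density}
  e_h:=\frac{|\nabla h|^2}{4\re h}
  =\frac P{2y}+\frac{y|\nabla P|^2}{2P}\le\frac Py.
\end{equation}
Near a real point $x\notin\bigcup E_j$, the map $h$ is smooth up to the
axis, $e_h$ is bounded, $|dh|=O(y)$, and $h(x)=i\mu((x,\infty))$.

\textbf{Step 2. The kernel.}
Choose $\varepsilon>0$ so small that
$F^{-1}(E_j+i\varepsilon)\subset B(c_j,r/2)$ for all $j$. The domain
$\Omega':=\{\im F>\varepsilon\}$ is bounded by an analytic curve. On
$X\cap\Omega'$ let
\[
  \zeta:=h\circ(F-i\varepsilon),\qquad
  g:=\frac{|d\zeta|^2}{4\re\zeta},\qquad \nu:=d\im\zeta,
\]
and let all three be zero on $X\setminus\Omega'$. By Step~1, $g$ is
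locally bounded, and $\re\zeta$ and $\nu$ are continuous. The form $\nu$
is closed, since the boundary values of $\im\zeta$ are locally constant
on $X\cap\partial\Omega'$. By Stokes' formula, its period around the
$j$th disk is $\mu(E_j)=1/N$. Therefore $\nu-\lambda=d\psi$ for a real
$C^1$ function $\psi$ on $X$. Put $\psi_0:=\psi-\im\zeta$ and
\[
  K(z,w):=\Delta\bigl(\zeta(z),\zeta(w)\bigr)
  +i\bigl(\psi_0(z)-\psi_0(w)\bigr).
\]

The jumps of $\im\zeta$ cancel, by \eqref{eq:chord}, so $K$ is
continuous. It clearly satisfies $(K_1)$. Condition $(K_2)$ follows from
Lemma~\ref{lem:triple}, because $\HH$ involves only the sum of the
imaginary parts. A piecewise analytic path splits into finitely many
pieces in $\Omega'$ or in its complement. On a piece of the first kind,
$K(z,w)+i\int\lambda$ differs from $\Delta(\zeta(z),\zeta(w))$ by an
imaginary constant. On a piece of the second kind it is constant. So
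Lemma~\ref{lem:lip} gives $(K_3)$.

\textbf{Step 3. The energy above height $u$.}
By conformal invariance, the integral in \eqref{eq:energy} is
$\iint_We_h\,dA$, where
\[
  W:=(F-i\varepsilon)(\Omega'\cap X\cap B(0,20))\subset\{0<y<1\}.
\]
Let $H(y):=\int_\R P\log P\,dx$. Then
$H''(y)=\int_\R|\nabla P|^2/P\,dx\le y^{-2}$, and $H(1)$ and $H'(1)$ are
bounded by absolute constants. Hence $-uH'(u)\le C$, and
\[
  \int_u^1yH''\,dy=H'(1)-uH'(u)-H(1)+H(u)\le\log\frac1{Nu}+C.
\]
By \eqref{eq:density}, the energy in the strip $u<y<1$ is at most
\[
  \frac12\log\frac1u+\frac12\log\frac1{Nu}+C.
\]

\textbf{Step 4. The energy below height $u$.}
We have $e_h(w)\le\pi^{-1}\int|w-x|^{-2}d\mu(x)$. The pairs with
$0<y<u$ and $|w-x|\ge u$ contribute $O(1)$. For the remaining pairs, fix
a smooth function $\chi$, supported in $\D$ and equal to $1$ on
$B(0,1/2)$, and put
\[
  \chi_j(w):=\chi\bigl((F^{-1}(w+i\varepsilon)-c_j)/r\bigr).
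\]
Then $\chi_j=1$ on $E_j$, $\chi_j=0$ on $W$, and
$\iint|\nabla\chi_j|^2dA\lesssim1$. For $\im w'>0$, integrate
$\nabla\chi_j$ along the broken line from $x$ to $x+2i|w'|$ to $x+w'$.
The Cauchy--Schwarz inequality gives
$\int_\R|\chi_j(x+w')-\chi_j(x)|^2dx\lesssim|w'|$. Consequently,
\[
  \int_{E_j}\iint_{W\cap B(x,u)}\frac{dA(w)}{|w-x|^2}\,dx
  \lesssim\iint_{|w'|<u}\frac{dA(w')}{|w'|}\lesssim u\le|E_j|.
\]
Divide by $|E_j|$ and average over $j$. These pairs also contribute
$O(1)$, and \eqref{eq:energy} follows.
\end{proof}

\subsection{Combining the two sides}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose that $\Gamma$ passes through $\infty$, and that
Proposition~\ref{prop:kernel} applies to its two sides, with lower
bounds $u$ and $v$. Let $(K_i,g_i)$ and $(K_e,g_e)$ be the resulting
kernels and fields. For $0\le\theta\le1$ define
\[
  K(z,w):=\bigl[K_e(z,w),K_i(z,w)\bigr]_\theta,\qquad
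  g:=\theta^2g_i+(1-\theta)^2g_e.
\]
Condition $(K_1)$ holds because conjugation is an isometry, and $(K_2)$
holds by Proposition~\ref{prop:convex}. Since the two sides are
disjoint,
\[
  \length_g=\theta\length_{g_i}+(1-\theta)\length_{g_e}.
\]
Imaginary translations are isometries, so \eqref{eq:npc} gives $(K_3)$.
Proposition~\ref{prop:area} and \eqref{eq:energy} now yield
\eqref{eq:scheme}, with an absolute constant. Take $\theta=a/(a+b)$,
multiply by $(a+b)^2$, and use
\[
  \frac{a^2+b^2}2-\frac{(a+b)^2}4=\frac{(a-b)^2}4.
\]
This gives \eqref{eq:main}.

Now let $\Gamma$ be bounded. The disks meet $\Gamma$, so
$N\lesssim r^{-2}$, and we may assume that $r$ is small. Fix two
distinct points of $\Gamma$. At least half of the disks stay a definite
distance from one of them. A fixed M\"obius map sends that point to
$\infty$ and those disks into $B(0,1/2)$. Their images lie in disks
$B(c_j,r'/4)$ with $r'\asymp r$, and a fixed proportion of the disks
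$B(c_j,3r')$ can be chosen disjoint. Normalize the two half-plane maps
by \eqref{eq:normal}. Their Poisson kernels at the base points are
bounded, so the corresponding sets $E_j$ have measures $\gtrsim u$ and
$\gtrsim v$. The first part of the proof applies, and the constant
factors are absorbed by the exponential in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corner}\textup{(1)}]
We ignore a measure if its exponent is zero. Only $O(r^{-2})$ of the
disks meet $\Gamma$. For large $A$, we may therefore discard those on
which one of the measures is less than $r^A$. Sort the other disks into
$O(\log^2(1/r))$ classes according to the dyadic sizes of their
measures. Since $N\le N^{(a-b)^2/4}$, Theorem~\ref{thm:main} bounds the
sum over each class by $r^{(a+b)^2/2-o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Given $\varepsilon>0$, the set $E$ is a countable union of sets on which
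$\omega_i(B(x,r))\ge r^{\alpha_i+\varepsilon}$ and
$\omega_e(B(x,r))\ge r^{\alpha_e+\varepsilon}$ for all $r$ below a fixed
bound. For arbitrarily small $r$, one of these sets contains the centers
of at least $r^{\varepsilon-d}$ disjoint disks of radius $r$. Apply
\eqref{eq:scheme}, and let $r\to0$ and then $\varepsilon\to0$:
\[
  \theta^2(2\alpha_i-d)+(1-\theta)^2(2\alpha_e-d)\ge\frac{2-d}2,
  \qquad0\le\theta\le1.
\]
The values $\theta=0,1$ give the positivity assertions, and minimizing
in $\theta$ gives \eqref{eq:dim}.
\end{proof}

\begin{rem}\label{rem:local}\rm
On a chord-arc curve these estimates hold uniformly on subarcs. More
precisely, for disks meeting a subarc $J$, we may replace $r$,
$\omega_i$ and $\omega_e$ by $r/\length J$, $\omega_i/\omega_i(J)$ and
$\omega_e/\omega_e(J)$, with constants independent of $J$. It suffices
to check this for short $J$. After the M\"obius map used above, rescale
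$J$ to have diameter about $1$ in $B(0,1/2)$. Each half-plane map $F$
extends to a quasisymmetric map of the plane \cite{Pom}, so
$\operatorname{diam}F(B(0,20))\lesssim|F(J)|$. We can thus arrange
\eqref{eq:normal} with $|F(J)|\asymp1$, and the proofs are unchanged.
\end{rem}

\section{Sharpness of the threshold: Theorem \ref{thm:corner} (2)}
\label{sec:sharp}

Let $a,b>0$ and $|a-b|<2$, and put $\theta:=a/(a+b)$ and
$\tau:=(a+b)^2/2$. Let $V_i:=\{0<\arg z<2\pi\theta\}$, and let $V_e$ be
the complementary sector. Their exponents $\alpha_i=1/(2\theta)$ and
$\alpha_e=1/(2-2\theta)$ satisfy $a^2\alpha_i+b^2\alpha_e=\tau$.

\textbf{Construction of the curve.}
Fix a simple polygonal arc $\Lambda$ in $\overline\D$ from $-1$ to $1$,
which agrees with $\partial V_i$ in $B(0,1/2)$ and ends with the segment
$[0,1]$. For small $\ell>0$, modify $\partial V_i$ by replacing the
horizontal diameter of $B(3/4,\ell)$ with $3/4+\ell\Lambda$. Put
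\[
  S_0(z):=z/2,\qquad S_1(z):=3/4+\ell z/4.
\]
In each of the disjoint disks $S_0(\D)$ and $S_1(\D)$, the new curve is
a copy of $\partial V_i\cap\D$. Repeat the modification in these disks,
and then in every disk $S_w(\D)$, where
$S_w=S_{w_1}\circ\dots\circ S_{w_n}$. Close the limiting arc by a
polygon outside $B(0,2)$, with $V_i$ on the interior side, and call the
result $\Gamma$.

The curve is rectifiable, since $1/2+\ell/4<1$. It is also chord-arc.
Indeed, by rescaling it suffices to consider two points which do not lie
together in $S_0(\overline\D)$ or in $S_1(\overline\D)$. Such points are
either a definite distance apart or lie on a fixed polygonal part of
$\Gamma$.

\textbf{Estimates for harmonic functions.}
Let $\Omega$ be either side of $\Gamma$, with sector $V$ and exponent
$\alpha$. Let $Y(z)$ be the power $z^\alpha$ or $\bar z^\alpha$ which
maps $V$ onto the upper half-plane and preserves the positive axis. For
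a positive harmonic function $G$ on the part of $\Omega$ near
$\overline\D$, put $k(G):=\inf_{V\cap\T}G/\im Y$. We claim that
\begin{equation}\label{eq:two}
  k(G\circ S_0)\ge2^{-\alpha}(1-C\ell^2)\,k(G),\qquad
  k(G\circ S_1)\ge c\,\ell\,k(G),
\end{equation}
with $c,C>0$ independent of $\ell$.

The domain $\Omega$ contains the set $V'$ obtained from $V\cap\D$ by
removing the disks $2^{-n}\overline{B(3/4,\ell)}$, $n\ge0$. In the
coordinate $Y$, these disks lie in $B(x_n,C_0\ell x_n)$, where
$x_n=(3\cdot2^{-n-2})^\alpha$. The maximum principle in $V'$ gives
\[
  G\ge k(G)\,\im Y\,
  \Bigl(1-\sum_{n\ge0}\frac{(C_0\ell x_n)^2}{|Y-x_n|^2}\Bigr).
\]
On $|z|=1/2$ the sum is $O(\ell^2)$, which proves the first inequality.
At the point $3/4\pm iA\ell$ of $V$, for a large fixed $A$, the sum is at
most $1/2$, so $G\gtrsim\ell k(G)$ there. After rescaling by $1/\ell$,
the domain
\[
  \bigl(\Omega\cap B(3/4,2A\ell)\bigr)\setminus
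  S_1\bigl(\overline{B(0,9/10)}\bigr)
\]
does not depend on $\ell$, and its boundary is straight near $S_1(\T)$.
Harnack's inequality and Hopf's lemma give the second inequality.

\textbf{Growth of the sums.}
Let $G_i,G_e$ be Green functions with poles outside $B(0,2)$, let $r_w$
be the ratio of $S_w$, and set
\[
  \Phi_w:=k(G_i\circ S_w)^{a^2}\,k(G_e\circ S_w)^{b^2}\,r_w^{-\tau}.
\]
Since $a^2+b^2-\tau=(a-b)^2/2$, the estimates \eqref{eq:two} give
\[
  \Phi_{w0}\ge(1-C\ell^2)\Phi_w,\qquad
  \Phi_{w1}\ge c\,\ell^{(a-b)^2/2}\Phi_w.
\]
As $(a-b)^2/2<2$, we can fix $\ell$ so that the two factors have sum
greater than $1$. For small $\varepsilon>0$, it follows that
\[
  \Phi_{w0}r_{w0}^\varepsilon+\Phi_{w1}r_{w1}^\varepsilon
  \ge\Phi_wr_w^\varepsilon.
\]
Stop each branch the first time that $r_w\le r/2$. The stopped words
satisfy $r_w\asymp r$ and $\sum\Phi_w\gtrsim r^{-\varepsilon}$.

The comparison of Green's function with harmonic measure on a chord-arc
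domain \cite{JK} gives $\omega(B(S_w(0),r))\gtrsim k(G\circ S_w)$ on
each side. The stopped disks $S_w(\D)$ are disjoint, so the disks
$B(S_w(0),r)$ split into boundedly many disjoint families. Hence
$\Sigma_\Gamma(a,b;r)\gtrsim r^{\tau-\varepsilon}$. \qed

\section{Besov traces on chord-arc curves: Theorem \ref{thm:besov}}
\label{sec:besov}

We use the criterion of Wei and Zinsmeister
\cite[Theorem~4.2 and the trace identification following it]{WZ2}. On a
bounded chord-arc domain, \eqref{eq:trace} and the energy comparison
hold if the weight
\[
  W(z):=(1-|z|)^{(1-s)p-1}|\varphi_i'(z)|^{1-sp}
\]
satisfies the B\'ekoll\'e--Bonami condition
\[
  \sup_Q\Bigl(\frac1{|Q|}\iint_QW\,dA\Bigr)
  \Bigl(\frac1{|Q|}\iint_QW^{-1/(p-1)}dA\Bigr)^{p-1}<\infty,
\]
where $Q$ runs over the Carleson boxes of $\D$.

On the inner half of the box over an arc $I$, we have
$|\varphi_i'|\asymp\length\varphi_i(I)/|I|$; see \cite{Pom}. Fix an arc
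$I_0$, and for its dyadic subarcs $I$ put
\[
  x_I:=\frac{|I|}{|I_0|},\qquad
  y_I:=\frac{\length\varphi_i(I)}{\length\varphi_i(I_0)}.
\]
The condition for the box over $I_0$ becomes
\begin{equation}\label{eq:BB}
  \Bigl(\sum_Ix_I^p\,y_I^{1-sp}\Bigr)
  \Bigl(\sum_Ix_I^{p/(p-1)}y_I^{(sp-1)/(p-1)}\Bigr)^{p-1}\lesssim1.
\end{equation}
The second sum is bounded, since $sp\ge1$ and $y_I\le1$.

For the first sum, take
\[
  a:=\sqrt p,\qquad b:=\frac{\gamma\sqrt p}{2-\gamma}.
\]
The assumption on $p$ says precisely that $a-b\ge2$. The arcs
$\varphi_i(I)$ with $2^{-n-1}<y_I\le2^{-n}$ have bounded overlap, by
quasisymmetry. They lie in disks of relative radius about $2^{-n}$ which
split into boundedly many disjoint families. By \eqref{eq:holder}, each
has relative exterior harmonic measure $\gtrsim2^{-n/\gamma}$.
Theorem~\ref{thm:corner}(1) and Remark~\ref{rem:local} therefore give
\[
  \sum_{2^{-n-1}<y_I\le2^{-n}}x_I^p
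  \lesssim2^{-n((a+b)^2/2-b^2/\gamma-\varepsilon)}
  =2^{-n(p/(2-\gamma)-\varepsilon)}.
\]
Since $sp-1<p/(2-\gamma)$, summation over $n$ proves \eqref{eq:BB}.

For the last assertion, take the curve of \cite[Section~6.3]{WZ1} with
interior angle $(2-\gamma)\pi$. It is smooth except at one corner with
straight sides. Near the preimage of the corner,
$|\varphi_e'(e^{it})|\asymp|t-t_0|^{\gamma-1}$, so \eqref{eq:holder}
holds. It is shown there that $\im z^{1/(2-\gamma)}$ has Lipschitz
boundary values, and that its weighted energy is infinite when
$s\ge1/p+1/(2-\gamma)$. \qed

\begin{appendices}
\section{Contact sets and Stokes' formula}

We use the notation of Section~\ref{sec:area}, and put
\[
  \mathcal P:=\{(\xi,t):\ 1\le t\le T,\ |\xi|\le14t\}.
\]
By property (b) in Step~1, $\mathcal S$ lies in $\mathcal P$ and avoids
its lateral boundary.

\begin{lemma}\label{lem:app}
\begin{itemize}
\item[\rm(1)] There is a finite subanalytic triangulation of $\mathcal P$,
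with analytic open simplices, such that over each open simplex $Z$
consists of finitely many distinct analytic branches. They extend
continuously to the closed simplex. The set $\mathcal S$ contains no
$3$-simplex, and there are exactly two branches over each of its
$2$-simplices.
\item[\rm(2)] At all but finitely many points of an edge, the adjacent
sheets whose two branches have distinct limits are those described in
Cases~1 and~2 of Step~4.
\item[\rm(3)] Stokes' formula holds for $\vartheta$ on each sheet, and
\eqref{eq:dK} holds almost everywhere on each sheet for the tangential
differential of $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:crit}, a contact point solves $\bar z=R(z)$, where
$R=(f+\bar\xi)/t$ is rational of degree $2N\ge2$. It is thus a fixed
point of the rational map $z\mapsto\overline{R(\overline{R(z)})}$ of
degree $4N^2$. So $Z(\xi,t)$ is finite.

By (a) and (b), all contact points over $\mathcal P$ lie in a compact
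set near which $U$ is analytic. The graph of $Z$ is therefore compact
and subanalytic. The stratification and triangulation theorems for
subanalytic sets \cite{Ha1,Ha2} give the simplices and the branches. The
cluster set of a branch at a boundary point of its simplex is a
connected subset of a finite set. This gives the continuous extension.

Let $\mathcal L(\xi,t)$ be the maximum value. It is convex, and its
subdifferential is the convex hull of the points $(z,-|z|^2/2)$,
$z\in Z$. It is differentiable almost everywhere, so $\mathcal S$ has no
interior. On a $2$-simplex all these points define the same tangential
differential, and hence they lie on a line. A line meets the paraboloid
in at most two points.

(2) At a generic point of the edge, restrict $\mathcal L$ to a
transversal plane. In Case~1 take the plane $t=\mathrm{const}$. In
Case~2 take the plane spanned by the $t$-direction and the direction of
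the line containing $Z$. The subdifferential of the restriction is a
polygon, possibly a segment, whose vertices correspond to the points of
$Z$. It is inscribed in a circle in Case~1, and in a concave parabola in
Case~2.

Each adjacent sheet cuts the plane in an arc with a limiting direction.
For a convex function, limits of subgradients taken along a direction
lie in the face of the subdifferential exposed by that direction. Hence
a sheet whose branches have distinct limits corresponds to a side of the
polygon, and leaves along its outer normal. Every side occurs, since the
limit must change from one endpoint to the other as the direction passes
that normal. It occurs only once, by monotonicity of the
subdifferential. On the parabola, the sides joining consecutive points
have normals with positive $t$-component, and the side joining the two
extreme points has a normal with negative $t$-component.

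(3) The function $\sqrt M$ is locally Lipschitz and vanishes on the
diagonal. So $M/\eta$, extended by zero, is locally Lipschitz, as is
$\im K$. Thus $\vartheta=Me_2+\frac12\im K\,d\tau$ is the restriction of
a form with Lipschitz coefficients in the variables $(\xi,t,z,w)$. The
graph of $(z,w)$ over a closed sheet is a compact subanalytic chain. It
has finite area and finite boundary length, and Stokes' formula holds on
it for smooth forms \cite{Ha1}. The same applies to the parts cut off by
planes $t=\mathrm{const}$, and to the plane regions used in Step~3.
Mollify the coefficients of $\vartheta$. They converge uniformly, and
their tangential derivatives are bounded and converge weak-$*$ on the
open sheet. Stokes' formula therefore passes to the limit.

Finally, mollify $K$ on $X\times X$. Since $z$ and $w$ are local
diffeomorphisms, $g$ is continuous at both $z$ and $w$ at almost every
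point of a sheet. At such a point, the differentials of the mollified
kernels approach the compact convex set of differentials allowed by
\eqref{eq:dK}. The weak-$*$ limit of their tangential parts, which is the
tangential differential of $K$, thus lies almost everywhere in the
restriction of that set.
\end{proof}
\end{appendices}

\end{document}
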